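# Self-intersection local times of tree-indexed walks in critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I_n$ be the self-intersection local time of a random walk on $\mathbb Z^8$ indexed by a uniform tree with $n$ vertices. Penalizing $I_n$ defines a branched polymer, whose critical dimension is eight. If the penalty is weak or the steps are spread out, we prove that the partition function is equivalent to $C\tau^n(\log n)^{1/3}$. We also prove that the polymer, rescaled by $n^{1/4}(\log n)^{1/9}$, converges to the integrated super-Brownian excursion. The results cover spread-out lattice trees.

## 1. Introduction

### Position of the problem

Fix an integer $\Lambda\ge1$ and let $\Omega=\{x\in\mathbb Z^d:0<\|x\|_\infty\le\Lambda\}$. Choose a uniform tree on $\{1,\dots,n\}$ and give its edges independent steps, uniform in $\Omega$. Let $X_v$ be the sum of the steps from the root $1$ to $v$, and set
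$$l_n(x)=\#\{v:X_v=x\},\qquad I_n=\sum_x l_n(x)^2 .$$
For $0<\lambda\le1$, the partition function and the polymer measure are
$$\mathcal Z_n=E\big[(1-\lambda)^{(I_n-n)/2}\big],\qquad dQ_n=\mathcal Z_n^{-1}(1-\lambda)^{(I_n-n)/2}\,dP .$$
Each pair of vertices sent to the same point costs a factor $1-\lambda$. For $\lambda=1$ we have $\mathcal Z_n=P[I_n=n]$, and $Q_n$ is the uniform measure on lattice trees [5].

For an ordinary walk the critical dimension is four. Castell [7] found the upper tail of the self-intersection local time there, with polymer models among her motivations. Repulsive polymers involve the opposite tail, and require more than an exponential rate: one wants the prefactor, and the size and shape of the polymer. In the critical dimension the prefactor and the size should carry powers of a logarithm. For generating functions of the weakly self-avoiding walk, this was proved in [2, 3] by renormalizing a supersymmetric field theory.

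A tree-indexed walk has extension $n^{1/4}$, and its critical dimension is eight [14]. Table 1 summarizes the situation, $t_n$ being the number (or the volume) of branched polymers with $n$ vertices, up to translation. We know of no earlier proof of a logarithmic correction for $d=8$.

*Table 1. Branched polymers.*

| $d$ | Model | Order of $t_n\kappa^{-n}$ | Size | References |
|---|---|---|---|---|
| $2,3$ | continuum | $n^{-1}$, $n^{-3/2}$ | | [6] |
| $>8$ | spread-out | $n^{-5/2}$ | $n^{1/4}$ | [8, 9, 10] |
| $8$ | spread-out | $n^{-5/2}(\log n)^{1/3}$ | $n^{1/4}(\log n)^{1/9}$ | this paper |

### Main results

From now on $d=8$. Let $R^2$ be the variance of one coordinate of a step, and set
$$\gamma=\frac{\lambda}{96\pi^4R^8}.$$
There are absolute constants $\gamma_0,c>0$ for which the following statements hold.

**Theorem 1 (Exponential moments).** *If $\gamma\le\gamma_0$, there are $\tau\in(0,1)$ and $C_1=(9\gamma/4)^{1/3}(1+O(\gamma^c))$ such that*
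$$\mathcal Z_n\sim C_1\tau^n(\log n)^{1/3}\qquad(n\to\infty).$$

For $\lambda=1$ we have $t_n=|\Omega|^{n-1}n^{n-2}\mathcal Z_n/n!$, which gives the following.

**Corollary 2 (Lattice trees).** *For $\Lambda$ large enough, there are $C,\kappa>0$ such that $t_n\sim C\kappa^nn^{-5/2}(\log n)^{1/3}$.*

The integrated super-Brownian excursion (ISE) is a random probability measure on $\mathbb R^8$, characterized as follows [1]. The origin and $p-1$ points sampled from it are distributed as the positions of the $p$ labelled leaves of a trivalent tree. The shape and the edge lengths $x_e$ of this tree have density $xe^{-x^2/2}$, where $x=\sum_ex_e$. Its edges carry independent $\mathcal N(0,x_e\mathrm{Id})$ increments.

**Theorem 3 (Scaling limit).** *If $\gamma\le\gamma_0$, there is $C_2=R(9\gamma/4)^{1/9}(1+O(\gamma^c))$ such that, under $Q_n$, the empirical measure of the points*
$$\frac{X_v}{C_2\,n^{1/4}(\log n)^{1/9}},\qquad 1\le v\le n,$$
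*converges in law to ISE.*

**Remark 1.** The powers $1/3$ and $1/9$ are those suggested by the $(8-\varepsilon)$-expansion of [14, 15].

### Sketch of the proof

Along the path between two vertices, a tree is a row of smaller trees, which we call bushes. We give each bush its true weight, but let vertices of different bushes interact only up to graph distance $s$. We then argue by induction on this memory $s$.

Cutting the row in two costs only a power of $\log s$, while the interactions added when $s$ doubles are rarely felt. The second effect dominates, so the exterior square of the transfer operator is a strong contraction. This gives exponential mixing, with errors far below any power of $\log s$.

Mixing reduces the model to four numbers: an amplitude $a$, a diffusion constant $D$, the weight $V$ of a branching point and the weight $N$ of a first collision. Counting the collisions at distance about $s$ yields
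$$\frac{d\log a}{d\log s}\approx\hat u,\quad \frac{d\log D}{d\log s}\approx\frac{\hat u}2,\quad \frac{d\log V}{d\log s}\approx-3\hat u,\quad \frac{d\log N}{d\log s}\approx-\frac{\hat u}2,$$
where $\hat u=\gamma a^4V^2ND^{-4}$. Hence $a$ grows like $(\log s)^{2/9}$. A local limit theorem for the total size of the bushes then allows us to fix $n$.

Several ingredients are borrowed. Finite memory is classical for self-avoiding walks [12], and Bolthausen [4] differentiates in such a cutoff. The skeleton decomposition and the continuity argument in the fugacity are those of the lace expansion [9]. First-collision decompositions are used throughout [13].

### An open question

The proof needs $\gamma$ small, so it does not reach nearest-neighbour lattice trees. It also relies on the uniqueness of paths in a tree. Whether Corollary 2 holds for lattice animals remains open.

Section 2 treats one row of bushes, and Section 3 treats several rows joined together. Section 4 contains the induction. Theorems 1 and 3 are proved in Section 5.

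## 2. Estimates for one line

This section introduces three induction hypotheses and draws their consequences.

We divide all positions by $R$. Put $\delta(x)=R^81_{x=0}$ and $\beta=\lambda R^{-8}=6(2\pi)^4\gamma$. Then $\lambda1_{x=0}=\beta\delta(x)$, and $\delta(x)=(2\pi)^{-8}\int_{\mathbb T}e^{ik\cdot x}dk$ with $\mathbb T=[-\pi R,\pi R]^8$. Uniformly in $\Lambda$, a sum $\Sigma_m$ of $m$ steps satisfies
$$Ee^{|\Sigma_m|/\sqrt m}\le C,\qquad E\delta(\Sigma_m-x)\le Cm^{-4},\qquad |Ee^{ik\cdot\Sigma_m}|\le e^{-cm(|k|^2\wedge1)}\quad(k\in\mathbb T).\tag1$$
The first bound is Hoeffding's. The third is standard [11], and gives the second by Plancherel's formula.

*Step 1. Bushes and lines.* Put
$$c_n(z)=\frac{n^{n-1}}{n!}\mathcal Z_nz^n,\qquad g=\sum_nc_n(z),\qquad\chi=\sum_nnc_n(z).$$
The radius of convergence $z_c$ is at least $1/e$. It is finite, as one sees by counting paths whose first coordinate increases. We work with $z\le z_c$ such that $g<\infty$. A *bush* is a rooted embedded tree, weighted by the measure $\sum_nc_n(z)Q_n$ of mass $g$.

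Mark $p$ vertices of a tree, the first being the root. They span a subtree, the *skeleton*, whose vertices we call *sites*. Deleting its edges leaves one bush at each site. By the product rule for exponential generating functions, a sum over marked trees is a sum over skeletons with independent steps and bushes. Each pair of vertices $x,y$ in distinct bushes contributes a factor $1-\lambda1_{X_x=X_y}$. Dropping some of these factors gives an upper bound, and we call this *cutting*.

A *line* of length $m$ is a skeleton made of $m$ sites in a row. The variable at a site consists of its bush and the step arriving there. Steps are bounded, and we ignore the $O(1)$ of them gained or lost when lines are joined. For an interval $J$, let $X_J$ be the sum of its steps and $S_J$ the number of vertices in its bushes. We omit $J$ for the whole line.

At *memory* $s\in[0,\infty]$, we keep only the factors of pairs at graph distance at most $s$. The weights inside the bushes are unchanged. Let $Z^s_m[\Phi]$ be the resulting integral of $\Phi$, let $Z_m^s=Z_m^s[1]$, and let $P^s_m,E^s_m$ be the normalized law and expectation. For $s'<s$, the total variation distance between $P_m^s$ and $P_m^{s'}$ is at most $1-Z_m^s/Z_m^{s'}$.

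By cutting, $Z_m^s$ is submultiplicative. We set
$$\mu_s=-\inf_m m^{-1}\log Z_m^s,\qquad W_m^s[\Phi]=e^{\mu_sm}Z_m^s[\Phi],$$
so that $W_m^s=W_m^s[1]\ge1$ and $\mu_s\uparrow\mu_\infty$. Since $\chi=\sum_mZ_m^\infty$, we have $\mu_\infty>0$ for $z<z_c$.

Cutting a skeleton with three marks gives $z\chi'\le(1+\chi)^4$ coefficientwise. Hence $\chi(z_c)=\infty$, for otherwise the partial sums of $\chi$ would remain bounded beyond $z_c$.

Fix the variables outside an interval $J$ with $|J|\ge s$. The interaction of $J$ with the outside is then a product $ff'$, where $f$ and $f'$ are $[0,1]$-valued functions of the first and last $s$ variables of $J$ respectively. The letters $f,f'$ always denote such functions.

*Notation.* For $s\ge1$, set
$$u=\frac{\gamma}{1+\frac92\gamma\log s},\quad A=(\gamma/u)^{2/9},\quad B=A^{1/2},\quad K=\lceil\log^2u\rceil,\quad L=u^{-1/1000}.$$
These functions change by a factor $1+o(1)$ when $s$ is multiplied by a bounded power of $u$, and we usually omit their argument. Here $o(1)$ tends to zero with $u$. We write $O^*(x)$ for $O(K^Cx)$. A quantity is *negligible*, and denoted by $\eta$, if it is $O(u^{-C}e^{-cK})$. Lengths are rounded to integers, and the memories in the hypotheses below are powers of two.

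*Step 2. Mixing.* The first hypothesis at memory $s$ is:

**(H1)** $W_m\le3A$ for all $m$. There is a number $a_s$ such that, for $m\ge Ks$ and all $f,f'$,
$$|W_m/a_s-1|\le e^{-m/s},\qquad|W_m[ff']W_m-W_m[f]W_m[f']|\le e^{-m/s}.$$

**Lemma 4.** *Assume (H1). The following hold in any line, up to negligible errors in total variation.*

1. *Any family of at most $u^{-2}$ intervals, separated by gaps of at least $Ks$ sites, is independent.*
2. *An interval at distance at least $Ks$ from both ends follows a stationary law $P_\infty^s$.*
3. *The law of an initial or final interval, at distance at least $Ks$ from the other end, does not depend on the length of the line.*

*Proof.* Integrate (H1) over the variables on both sides of a gap of length $m\ge Ks$. As measures on the first $x$ and last $y$ variables,
$$W_{x+m+y}=W_m^{-1}\,W_{x+m}\otimes W_{m+y}+O(e^{-m/s})\,W_x\otimes W_y.\tag2$$
On these variables $P_{x+m+y}$ is therefore within $CA^2e^{-m/s}$ of $P_{x+m}\otimes P_{m+y}$. Iterate, and let the gaps tend to infinity to define the limit laws. ∎

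*Step 3. Gaussian estimates.* With an absolute constant $C_0$ fixed in Section 4, the second hypothesis is:

**(H2a)** $W_m[\exp(|X|/\sqrt{Bm})]\le3C_0A$ for $m\le Ls$.

**(H2b)** $E_m\exp(|X|/\sqrt{Bm})\le C_0$ for $Ls\le m\le s/u$.

Cutting at both ends of an interval $J$, we get in any line
$$E\exp\big(|X_J|/\sqrt{B|J|}\big)\le1/u.\tag3$$
This holds for $|J|\le Ls$ under (H1) and (H2a), and for $|J|\le s/u$ if (H2b) holds too. Thus every fixed $L^p$ norm of $X_J$ is $O^*(\sqrt{B|J|})$, and $|X_J|\le K\sqrt{B|J|}$ outside a negligible event.

Let $Y_0,Y_1$ be the first coordinates of the displacements over two adjacent intervals of length $Ks$. Define
$$D_s=(Ks)^{-1}E^s_\infty[Y_0^2+2Y_0Y_1],\qquad v_s(m)=E_m^s\big[(X^{(1)})^2\big].$$

**Lemma 5.** *Assume (H1) and (H2a). In any line, for $|J|\le s/u$,*
$$E(X_J^{(1)})^2=D_s|J|+O^*(Bs).\tag4$$
*If $m\in[4Ks,Ls]$ is a multiple of $Ks$, then*
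$$v_s(2m)-v_s(m)=D_sm+\eta Bs.\tag5$$
*If $D_s\ge0$, then*
$$Ee^{ik\cdot X_J}=e^{-D_s|k|^2|J|/2}+O^*\big(|k|\sqrt{Bs}\,(1+B|k|^2|J|)\big).\tag6$$

*Proof.* For $|J|<3Ks$, use (3). Otherwise split $J$ into $j$ cells of length $Ks$, the last one possibly longer but shorter than $2Ks$. By lattice symmetry, their displacements are centred and have scalar covariance matrices.

By Lemma 4, (3) and the Cauchy–Schwarz inequality, nonadjacent cells have covariance $\eta Bs$. Up to the same error, the interior cells have the stationary covariances, and the terms at the ends of a line do not depend on its length. This proves (4) and (5).

For (6) we use Tikhomirov's method [16], and may assume $\epsilon=|k|\sqrt{Bs}\le1$. Write $k\cdot X_J=\Sigma=\sum_b\xi_b$, a sum over the cells, and $\varphi(t)=Ee^{it\Sigma}$. Let $U_b$ and $U_b'$ be the sums of $\xi_{b'}$ over $|b'-b|\le1$ and $|b'-b|\le2$. For $0\le t\le1$, Taylor's formula gives
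$$E[\xi_be^{it\Sigma}]=E[\xi_be^{it(\Sigma-U_b)}]+itE[\xi_bU_be^{it(\Sigma-U_b')}]+O^*(\epsilon^3).$$
By Lemma 4 this equals $itE[\xi_bU_b]\varphi(t)+O^*(\epsilon^3)+\eta\epsilon$. Summing over $b$,
$$\varphi'(t)=-tD_s|k|^2|J|\,\varphi(t)+O^*(j\epsilon^3+\epsilon).$$
Integration gives (6). ∎

*Step 4. Local estimates.* We need these for both $Y=X$ and $Y=S$.

- For $X$, put $b(\theta)=100/(B|\theta|^2)$ and $\phi(m)=(Bm)^{-4}$, with $\theta\in\mathbb T$.
- For $S$, put $b(\theta)=(100A/|\theta|)^{1/2}$ and $\phi(m)=A/m^2$, with $|\theta|\le\pi$. Here $\delta$ means the indicator of $0$.

In both cases $\int e^{-cm/b(\theta)}d\theta\le C\phi(m)$.

Let $\rho_J$ be the modulus of the conditional expectation of $e^{i\theta\cdot Y_J}$, given the variables outside $J$. It depends only on the $2s$ variables adjacent to $J$. For $|J|=b$, set
$$\rho^s(b,\theta)=E_\infty^s\rho_J=\sup_\Phi\big|E_\infty^s[\Phi e^{i\theta\cdot Y_J}]\big|,$$
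where $|\Phi|\le1$ depends on the outside of $J$. This is nonincreasing in $b$.

Let $3Ks\le b_0\le b_1\le s/u$. We say that $Y$ is *smooth on $[b_0,b_1]$* if $\sup_yW_s[\delta(Y-y)]\le u^{-2}\phi(s)$ and
$$\rho^s(b,\theta)\le\tfrac12\quad\text{whenever }\max(b_0,b(\theta))\le b\le b_1 .$$
The third hypothesis is:

**(H3)** $X$ is smooth on $[L^{1/2}s,\,s/u]$.

**Lemma 6.** *Assume (H1), and let $Y$ be smooth on $[b_0,b_1]$. For $K^2b_0\le m\le b_1$,*
$$|W_m[ff'e^{i\theta\cdot Y}]|\le Ce^{-cm/b(\theta)}W_m[ff']+\epsilon(\theta),\qquad\int\epsilon(\theta)d\theta\le\eta\phi(m),\tag7$$
$$W_m[ff'\delta(Y-y)]\le C\phi(m)\,(W_m[ff']+\eta).\tag8$$

*Proof.* Let $b=\max(b_0,b(\theta))$. Place $j=\min(K,\lfloor m/3b\rfloor)$ intervals of length $b$, at distance at least $b$ from one another and from the ends. They are independent given the other variables. By Lemma 4,
$$|W_m[ff'e^{i\theta\cdot Y}]|\le W_m\Big[ff'\prod_J\rho_J\Big]\le2^{-j}W_m[ff']+\eta .$$
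This proves (7) on the set $\{b(\theta)\ge m/K\}$, whose volume is $O^*(\phi(m))$.

Off this set, split the line into pieces of lengths $s,s,m-4s,s,s$. Fix the second and fourth pieces, whose total weight is at most $9A^2$. The third piece contributes $\eta$, by the last display. The first and fifth contribute Fourier transforms of measures dominated by $W_s[Y\in\cdot]$. By Plancherel's formula, the modulus of their product has integral at most $u^{-C}\phi(m)$. This proves (7), and (8) follows by inversion. ∎

We apply (8) as follows. Take intervals $J_1,J_2$, more than $s$ apart, in a product of boundedly many lines. Let $F\in[0,1]$ depend on the variables outside them. Suppose that a constraint $\delta_1$ fixes $Y_{J_1}$ given everything outside $J_1$, and that a constraint $\delta_2$, not involving $J_1$, fixes $Y_{J_2}$. Integrating over $J_1$ and then over $J_2$ gives
$$E[F\delta_1\delta_2]\le C\phi(|J_1|)\,\phi(|J_2|)\,(EF+\eta).\tag9$$
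The same holds with a single constraint, and each constraint may concern $X$ or $S$.

**Lemma 7.** *Assume (H1) at memory $s$, and let $b\ge3Ks$.*

1. $\rho^s(b,\theta)\le|E^s_\infty e^{i\theta\cdot Y_{[1,b-2Ks]}}|+2E^s_\infty|e^{i\theta\cdot Y_{[1,Ks]}}-1|+\eta$.
2. *Let $s'<s$ be zero or satisfy (H1). Suppose $Z^s_{3b}/Z^{s'}_{3b}=1-o(1)$, and $\rho^{s'}(b',\theta)\le\frac12$ for some $b'\in[3Ks,b/7]$. Then $\rho^s(b,\theta)\le\frac12$.*

*Proof.* Point 1 holds because, by Lemma 4, the middle part of $J$ is almost independent of the outside. For point 2, put $J$ in the middle of a line of length $3b$, and replace $P^s_{3b}$ by $P^{s'}_{3b}$ at a cost $o(1)$. Condition on the complement of three separated subintervals of $J$ of length $b'$. This gives $|E[\Phi e^{i\theta\cdot Y_J}]|\le\frac18+o(1)$. ∎

## 3. Estimates for networks

In this section we evaluate the weight of several lines joined together, and bound the effect of one more collision.

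*Step 1. Definitions.* A *network* $\mathcal N$ is a connected system of lines, each end of which is free or belongs to one junction. There are two kinds of junctions.

- A *fork* is an extra site with its bush, joined by three edges to three ends.
- A *contact* puts two ends at the same position and at graph distance zero.

There is at most one cycle, and a factor $\delta$ forces its steps to add up to zero. We write $|\mathcal N|$ for the number of sites. Constants may depend on the number of lines, which is at most seven until the last step of Section 5.

The weight $Z^r(\mathcal N)$ at memory $r$ is defined as for a line, with one exception. Suppose that the shortest path from $x$ to $y$ crosses a contact. Let $l$ be the distance between their sites, and $h,h'$ their heights in their bushes. The factor of this pair is:

- kept if $h+h'<l$;
- taken with $\vartheta\lambda$ in place of $\lambda$ if $h+h'=l>0$;
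- omitted otherwise.

Here $\vartheta$ is uniform on $[0,1]$, independently for each contact.

Under the product of the laws $P_m^r$ of the lines, the weight of a junction depends only on its own variables and on the $r+1$ nearest sites of each of its lines. Suppose (H1) holds at memory $r$, there is no cycle, and all lines have length at least $4Kr$. Lemma 4 gives
$$Z^r(\mathcal N)=e^{-\mu_r|\mathcal N|}\,a_r^{\#\mathrm{lines}}\big(V_r^{\#\mathrm{forks}}N_r^{\#\mathrm{contacts}}+\eta\big).\tag{10}$$
Here $N_r$ is the limiting mean weight of a contact, and $V_r$ is $ge^{\mu_r}$ times that of a fork. At memory $0$, which we identify with memory $1/2$, the four parameters $a,D,V,N$ equal one. The last hypothesis is:

**(H4)** The numbers $a_s/A$, $D_s/B$, $V_sA^3$ and $N_sB$ lie in $[\frac12,2]$. From $s/2$ to $s$, the logarithms of $a,D,V,N$ change by at most $u^{1/50}$, and $\mu_s-\mu_{s/2}\le u^{0.99}/s$.

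We denote (H1)–(H4) by $\mathcal H(s)$. We also need a priori bounds on large bushes. For $j=1,2$, condition $(\mathrm B_j)$ requires, for all $m\ge1$, all $x$ and all dyadic $s$,
$$Z_m^\infty\le5jA(m),\qquad Z_m^\infty[\delta(X-x)]\le\frac{jL(m)}{A(m)m^4},\qquad\mu_s\ge-\frac{ju(s)^{0.98}}s.$$
We assume $(\mathrm B_2)$ in the rest of this section.

A collision is described by a quadruple $q=(i,j,h,h')$, where $i\ne j$ are sites and $h,h'\ge0$. Its length is $\sigma=l+h+h'$, where $l=d(i,j)$. Put
$$T^r(q)=\beta\,Z^r(\mathcal N)\Big[\sum_{x,y}\delta(X_x-X_y)\Big],$$
where $x$ has height $h$ in the bush of $i$, and $y$ has height $h'$ in that of $j$. Adding the factors of these pairs decreases the weight by at most $T^r(q)$.

Decomposing the two bushes along the paths to $x$ and $y$ produces two lines of lengths $h,h'$, the *arms*. To *detach* an arm is to cut all its interactions with the rest.

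**Lemma 8.** *If $\mathcal N$ has no cycle and $0\le r\le1/\gamma$, then*
$$Z^r(\mathcal N)-Z^\infty(\mathcal N)\le C\gamma L\,|\mathcal N|\,(r\vee1)^{-1}Z^0(\mathcal N).$$

*Proof.* Detach both arms. Use (1) if $l$ is the largest of $l,h,h'$, and $(\mathrm B_2)$ otherwise. This gives
$$T^0(q)\le C\gamma\,(A(\sigma)^2+L(\sigma))\,\sigma^{-4}Z^0(\mathcal N).$$
There are $O(|\mathcal N|\sigma^2)$ quadruples of length $\sigma$. Sum over $\sigma>r$. ∎

*Step 2. Regular networks.* Fix a scale $s\ge\gamma^{-0.91}$ and put
$$r_1=su^{0.58},\qquad r_2=su^{0.9},\qquad H=su^{-0.02}.$$
Assume $\mathcal H(r)$ for all $r\le r_1$. A network is *regular* if its lines have lengths $m_e\in[4Kr_1,su^{-0.01}]$ and its cycle, if any, has length $\sigma\in[s/2,s]$.

Let $\Pi(\mathcal N)$ be the right-hand side of (10) at $r=r_1$, without $\eta$. If there is a cycle, we multiply it by $(2\pi D_{r_1}\sigma)^{-4}$.

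**Lemma 9.** *If $\mathcal N$ is regular and $|k_e|\le K(Bs)^{-1/2}$ for each line $e$, then*
$$Z^{r_1}(\mathcal N)\big[e^{i\sum k_e\cdot X_e}\big]=\Pi(\mathcal N)\big(\mathsf G(k)+O(u^{1/4})\big).$$
*Here $\mathsf G$ is the characteristic function of independent $\mathcal N(0,D_{r_1}m_e\mathrm{Id})$ vectors, conditioned to close the cycle if there is one.*

*Proof.* Let $F$ be the product of the junction weights. By (H4), $EF\ge u^C$.

Remove $2Kr_1$ sites at each end of each line. By (3), the removed displacements are $O^*(\sqrt{Br_1})$ outside a negligible event. By Lemma 4, the remaining ones are independent of $F$ up to a negligible error. For $|k_e|=O^*((Bs)^{-1/2})$, (6) therefore gives
$$E\big[Fe^{i\sum k_e\cdot X_e}\big]=EF\cdot\Big(\prod_ee^{-D_{r_1}|k_e|^2m_e/2}+O^*(u^{0.28})\Big).$$
This settles the case without a cycle.

Otherwise write the constraint as a Fourier integral in $k$. For $|k|\le K^2(Bs)^{-1/2}$, use the last display. The other frequencies contribute $\eta s^{-4}$, by (7) applied to an interval of length $cs$ on the cycle. The Gaussian integral gives the result. ∎

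*Step 3. One more collision.* Let $r\in\{r_1,r_2\}$ and $\ell=4Kr$. The arm at $i$ is *good* if $h\ge\ell$ and $i$ lies on a line, at distance at least $\ell$ from its ends. For the arm at $j$ we require the same, and also $l>\ell$. Other arms are *bad*.

**Lemma 10.** *Let $\mathcal N$ be regular. If $q$ has $\nu$ bad arms, $h,h'\le H$ and $\sigma\ge L^2r$, then*
$$T^r(q)\le CuA^{1/2+2\nu}\sigma^{-4}\,\Pi(\mathcal N).$$
*The sum of $T^r(q)$ over such quadruples with $\sigma\in(\sigma_0,2\sigma_0]$ is at most*
$$CuA^{1/2}\Big(1+\frac{|\mathcal N|}{\sigma_0}\Big)\Big(\frac{A^2\ell}{\sigma_0}\Big)^{\nu}\,\Pi(\mathcal N).\tag{11}$$

*Proof.* After decomposing the two bushes, keep only the interactions at distance at most $r$, and detach the bad arms.

A good arm adds one fork and two lines, hence a factor $a_r^2V_r\le CA^{-1}$. A bad arm gives a factor at most $3A$. The factors $e^{-\mu_rh}$ and $e^{-\mu_rh'}$ are bounded, by $(\mathrm B_2)$. By (H4), the product (10) at memory $r_2$ is at most $C$ times its value at $r_1$.

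It remains to treat the constraints. If $\mathcal N$ has a cycle, choose on it an interval $J_1$ of length $cs$, away from the junctions and from $i,j$. The two arms, together with the path from $i$ to $j$ avoiding $J_1$, form a cycle of length at least $\sigma$. On it choose an interval $J_2$ of length $c\sigma$, away from the junctions and from $J_1$.

Now (9) gives a factor $C(Bs)^{-4}$ for the old cycle, if any, and $C(B\sigma)^{-4}$ for the new one. The first claim follows since $\beta B^{-4}A^{-2}\le CuA^{1/2}$.

Finally, each bad arm confines one of $i,j,h,h'$ to $O(\ell)$ values. So there are at most $C(|\mathcal N|+\sigma_0)\sigma_0^3(\ell/\sigma_0)^\nu$ quadruples in the sum, which gives (11). ∎

Let $Z^+(\mathcal N)$ be obtained from $Z^{r_1}(\mathcal N)$ by adding the full factor of every pair in distinct bushes at distance greater than $r_1$.

**Lemma 11.** *If $\mathcal N$ is regular, then $Z^+(\mathcal N)=\Pi(\mathcal N)(1+O(u^{1/60}))$.*

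*Proof.* By Lemma 9 it suffices to bound $Z^{r_1}-Z^+\le\sum_{\sigma>r_1}T^{r_1}(q)$.

If $h,h'\le H$, use $T^{r_1}\le T^{r_2}$ and sum (11) over dyadic $\sigma_0\ge r_1$. We have
$$uA^{1/2}\le u^{8/9},\qquad|\mathcal N|/r_1\le Cu^{-0.59},\qquad A^2\ell/r_1=O^*(u^{0.32-4/9}),$$
so these terms contribute $O^*(u^{0.05})\Pi$.

If $h>H$ and $h'\le h$, detach both arms. By $(\mathrm B_2)$, $T^{r_1}(q)\le C\gamma L(h)h^{-4}\Pi$. These terms add up to at most $CL|\mathcal N|^2H^{-2}\Pi\le Cu^{0.019}\Pi$. ∎

## 4. The induction

We now establish the hypotheses of the last two sections. Let $s_*$ be the largest power of two below $\gamma^{-0.92}$. A dyadic $s$ is *admissible* if $s\le s_*$ or $\mu_{s/2}\le u^{1/50}/s$. The admissible memories form an initial segment. For $z<z_c$ it has a last element $\bar s$, since $\mu_\infty>0$.

**Proposition 12.** *If $\gamma\le\gamma_0$ and $z\le z_c$, then $(\mathrm B_1)$ holds, and $\mathcal H(s)$ holds for every admissible $s$.*

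In Steps 1–5 we assume $(\mathrm B_2)$, fix an admissible $s$, and assume $\mathcal H$ at all smaller memories. Step 6 removes the assumption $(\mathrm B_2)$.

*Step 1. Comparison with a shorter memory.* Let $s_0=0$ if $s\le s_*$, and $s_0=s/L$ otherwise. Then
$$1-Z_m^s/Z_m^{s_0}\le u^{1/20}A^{-2}\qquad(s\le m\le Ls).\tag{12}$$
For $s\le s_*$ this follows from Lemma 8. Otherwise, sum (11) with $r=r_1$ over dyadic $\sigma_0\in[s_0,s/2]$, and use Lemma 11 for the denominator. This gives the stronger bound $O^*(u^{8/9}L^2)$.

*Step 2. Proof of (H1) and (H2a).* Put $\widetilde W_m[\cdot]=e^{\mu_{s_0}m}Z^s_m[\cdot]$, so that $\widetilde W_m\le3A$. By (12) and Lemma 4 at memory $s_0$, the first and last $s$ variables under $P_{3s}^s$ are within $\epsilon=Cu^{1/20}A^{-2}$ of a product law.

Consider a block of length $3s$, preceded by $s$ given variables $\zeta$. Let $\mathcal K(\zeta,\cdot)$ be the $\widetilde W$-measure of its last $s$ variables, including the interaction with $\zeta$. Then
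$$\mathcal K(\zeta,\cdot)=\widetilde W_{3s}\,(c(\zeta)\pi+\pi_\zeta),$$
where $\pi$ is a fixed probability, $0\le c(\zeta)\le1$, and $\pi_\zeta$ has total variation at most $C\epsilon$.

The measure $\pi\otimes\pi$ annihilates antisymmetric functions. Hence $\mathcal K\otimes\mathcal K$ acts on bounded antisymmetric functions with norm at most $CA^2\epsilon=Cu^{1/20}$.

Write $\widetilde W_m[ff']=\int\mathcal K^j\psi^{f'}d\pi^f$ with $j\ge m/3s-2$. The measure $\pi^f$ and the function $\psi^{f'}$ account for the two end pieces, and are bounded by $3A$. Apply $(\mathcal K\otimes\mathcal K)^j$ to $\psi^{f'}\otimes\psi^1-\psi^1\otimes\psi^{f'}$, and integrate against $\pi^f\otimes\pi^1$. For $m\ge Ks$ we obtain
$$|\widetilde W_m[ff']\widetilde W_m-\widetilde W_m[f]\widetilde W_m[f']|\le CA^4(Cu^{1/20})^j\le e^{-10m/s}.\tag{13}$$
Integrating over $x,y\le s$ further sites on the two sides gives
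$$|\widetilde W_{m+x+y}\widetilde W_m-\widetilde W_{m+x}\widetilde W_{m+y}|\le e^{-9m/s}.$$

By (12), the ratio $\widetilde W_{(j+1)s}/\widetilde W_{js}$ is $1+O(u^{1/20})$ at $j=K$. As long as these ratios exceed $1/2$, we have $\widetilde W_{js}\ge2^{-j}$, so consecutive ratios differ by at most $4^{j+1}e^{-9j}$. They all remain $1+O(u^{1/20})$, whence
$$0\le\mu_s-\mu_{s_0}\le Cu^{1/20}/s.\tag{14}$$

Thus (13) gives the last inequality of (H1). As $W_m\ge1$, the second differences of $\log W_m$ with increments at most $s$ are $O(e^{-8m/s})$. Since $\log W_m=o(m)$, summing twice proves the existence of $a_s$, with the required rate.

Finally let $m\le Ls$. Let $r<s$ be the largest memory with $L(r)r\le m$, or $r=0$ if there is none. By (14) and (H4), $(\mu_s-\mu_r)m\le0.1$. So $W_m^s\le e^{0.1}W_m^r$ as measures. The hypotheses at memory $r$, or (1), give (H2a) and $W_m^s\le2.5A$. The convergence to $a_s$ extends the bound $3A$ to all $m$.

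*Step 3. Proof of (H4).* Let $m_0=4K(s)K(s/2)s$, with $K(1/2)=1$, and let $m\in\{m_0,2m_0\}$. We use three networks whose lines have length $m$: one line, three lines joined at a fork, and two lines joined at a contact.

Suppose first that $s\le s_*$. By Lemma 8, $Z^s/Z^0=1-O(\gamma^{0.07})$ for these networks. By (10), (5) and the Cauchy–Schwarz inequality, the four parameters are $1+O(\gamma^{1/30})$. Lemma 8 with $r=s/2$ gives $\mu_s-\mu_{s/2}\le C\gamma L/s$. This proves (H4).

Now let $s>s_*$. For each integer $\sigma\in(s/2,s]$, switch on the pairs at distance $\sigma$ progressively:
$$Z^{\sigma-1}(\mathcal N)-Z^\sigma(\mathcal N)=\beta\int_0^1Z^{\sigma-1}(\mathcal N)\Big[\sum_{\{x,y\}}\delta(X_x-X_y)\prod_{\{x',y'\}\ne\{x,y\}}\big(1-\vartheta\lambda1_{X_{x'}=X_{y'}}\big)\Big]d\vartheta.\tag{15}$$
The sum and the product run over the interacting pairs at distance $\sigma$. Across the contact of $\mathcal N$, the pairs with $h+h'=l$ keep their reduced strength.

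Group the terms by quadruples. Call a term *regular* if both arms are good for $r=r_1$ and, when $i,j$ are on opposite sides of the contact, $l>h+h'+\ell$. By Lemma 10, the other terms contribute $O^*(uA^{5/2}u^{0.58})\Pi=O(u^{1.02})\Pi$ in total.

A regular term is a weight on a regular network $\mathcal N'$. It has two more forks, four more lines, a new contact joining $x$ to $y$, and a cycle of length $\sigma$.

To identify the interactions at the new contact, take $x',y'$ near it, at heights $h_1,h_2$ above sites at distance $l_1$ across it. Their distance in the original tree is $\sigma-l_1+h_1+h_2$. So their factor in (15) is exactly the one prescribed at a contact. The weight therefore lies between $Z^+(\mathcal N')$ and $Z^{r_1}(\mathcal N')$.

By admissibility and $(\mathrm B_2)$, $e^{-\mu_{r_1}(h+h')}=1+O(u^{1/50})$. Lemmas 9 and 11 and (H4) show that each regular term equals
$$6\hat u\,\sigma^{-4}\,\Pi(\mathcal N)\,(1+O(u^{1/60})),\qquad\hat u=\gamma a^4V^2ND^{-4},$$
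where the parameters are taken at memory $s/2$. Note that $\hat u\asymp u$.

We count the quadruples of length $\sigma$, up to errors $O^*(s^2)$.

- Within one line there are $\sum_l(m-l)(\sigma-l)=m\sigma^2/2-\sigma^3/6$.
- Between two lines of a fork there are $\sum_ll(\sigma-l)=\sigma^3/6$.
- Across a contact there are $\sum_{l>\sigma/2}l(\sigma-l)=\sigma^3/12$.

Sum over $\sigma$, and use Lemma 11 for $\mathcal N$. Up to $O(u^{1+1/70})$, the three values of $\log(Z^{s/2}/Z^s)$ are
$$\hat u\Big(\frac{3m}s-\log2\Big),\qquad\hat u\,\frac{9m}s,\qquad\hat u\Big(\frac{6m}s-\frac32\log2\Big).$$

To treat $D$, take one line and $G=(X^{(1)})^2$. The quantity $Z^s_m\,(v_s(m)-v_{s/2}(m))$ is the sum of the terms of (15) with the factor $v_{s/2}(m)-G$ inserted.

The event $G>K^3Bm$ contributes at most $\eta Bm\sigma^{-4}\Pi$ to each term. To see this, pass to memory $r_1$, detach the arms, and cut out of the cycle an interval of length $cs$. Its weight is bounded by (8). The constraint expresses its displacement through boundedly many others, to which (3) applies.

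By (4) and Lemma 11, $v_{s/2}(m)=D_{r_1}m+O^*(u^{1/60}Bm)$. In a regular term, the mean of $G$ is $D_{r_1}(m-l^2/\sigma)$ up to the same error. This follows from Lemma 11, from Lemma 9 at frequency $k=u^{0.1}(Bm)^{-1/2}$, and from
$$|x^2-2(1-\cos kx)/k^2|\le\min(x^2,k^2x^4).$$
Since $\sum_l(\sigma-l)l^2/\sigma\approx\sigma^3/12$, we obtain, with an absolute constant $c'$,
$$v_s(m)-v_{s/2}(m)=\hat uD_{s/2}\Big(\frac m2\log2-c's\Big)+O(u^{1+1/70}Bm).$$

Compare these four formulas with (10) and (5), at $m=m_0$ and $m=2m_0$. We get $\mu_s-\mu_{s/2}=O(u/s)$ and
$$\Big(\log\frac{a_s}{a_{s/2}},\,\log\frac{D_s}{D_{s/2}},\,\log\frac{V_s}{V_{s/2}},\,\log\frac{N_s}{N_{s/2}}\Big)=\hat u\log2\,\Big(1,\tfrac12,-3,-\tfrac12\Big)+O(u^{1+1/70}).\tag{16}$$

The errors at the dyadic memories beyond $r$ add up to $O(u(r)^{1/70})$. So the three quantities
$$D^2/a,\qquad a^3V,\qquad aN^2$$
remain $1+O(\gamma^{1/70})$. The same is true of $\hat ua^{9/2}/\gamma$, which is a product of their powers. By (16),
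$$a_s^{9/2}-a_{s/2}^{9/2}=\tfrac92\log2\cdot\hat ua_{s/2}^{9/2}\,(1+O(u^{1/70})).$$
Summing gives $a_s=A(1+O(\gamma^{1/70}))$, and (H4) follows.

*Step 4. Proof of (H2b).* Let $Ls\le m\le s/u$ and $\theta=\pm6/\sqrt{Bm}$. Split the line into blocks with lengths between $L^{1/2}s$ and $2L^{1/2}s$. By symmetry, (3), (4) and (H4), such a block $J$ satisfies, in any line,
$$E\exp(\theta X_J^{(1)})\le1+2\theta^2B|J|.$$

Let $J_1,J_2,\dots$ be the blocks of a given parity. Let $t_j$ be the end of the block following $J_j$, or $m$ if there is none. Put $x_0=1$ and
$$x_j=W_{t_j}\big[\exp\theta(X^{(1)}_{J_1}+\dots+X^{(1)}_{J_j})\big].$$
Apply (2) to the gap before $J_j$, and cut the error term at $t_{j-2}$. For $j\ge2$ this gives
$$x_j\le(1+3\theta^2B|J_j|)\,x_{j-1}+\eta\,x_{j-2},$$
while $x_1\le a_s(1+3\theta^2B|J_1|)$. Hence $x_j\le a_se^{144}$.

Combine the two parities by the Cauchy–Schwarz inequality, and use $|X|\le3\max_i|X^{(i)}|$. This proves (H2b), with $C_0$ the larger of $32e^{144}$ and the constant in (1).

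*Step 5. Proof of (H3).* If $L^{1/4}s\le b(\theta)\le s/u$, then Lemma 7(1), (3) and (6) give $\rho^s(b(\theta),\theta)\le\frac12$.

If $b(\theta)<L^{1/4}s$, then $\rho^{s_0}(L^{1/3}s,\theta)\le\frac12$, by (H3) at $s_0$ or by (1). Lemma 7(2) and (12) give $\rho^s(L^{1/2}s,\theta)\le\frac12$.

Finally, (14) and (8) at memory $s_0$, or (1), give $W^s_s[\delta(X-x)]\le CA\phi(s)$. The induction is complete.

*Step 6. The a priori bounds.* We show that $(\mathrm B_2)$ implies $(\mathrm B_1)$ for $z<z_c$. Since $2\bar s$ is not admissible, $\mu_{\bar s}>u(2\bar s)^{1/50}/2\bar s>0$. By (H4), $\mu_s\ge-u(s)^{0.99}/s$ for all dyadic $s$.

For $m\le\bar s\,u(\bar s)^{-1/2}$, let $r\le\bar s$ be the largest memory with $L(r)r\le m$, or zero. Then $e^{-\mu_rm}\le1.1$. By (H1) and (8), or by (1),
$$Z^\infty_m\le4A(m),\qquad Z^\infty_m[\delta(X-x)]\le CA(m)^{-1}m^{-4}.$$
For larger $m$, use memory $\bar s$, and for the second bound cut out a piece of length $L\bar s$. The factor $e^{-\mu_{\bar s}m}\le e^{-\sqrt{m/\bar s}}$ absorbs all losses. So $(\mathrm B_1)$ holds.

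Condition $(\mathrm B_1)$ is clear for small $z$. On compact subsets of $(0,z_c)$, only finitely many of its inequalities can fail, since $Z_m^\infty$ decays exponentially and $\mu_s>0$ for large $s$. The quantities involved are continuous in $z$; for $\mu_s$ this follows from concavity in $\log z$. By connectedness, $(\mathrm B_1)$ holds on $(0,z_c)$.

There we also have $Z_m^s\le3A(s)\exp(mu(s)^{0.98}/s)$ for all $m$. Monotone convergence then gives $(\mathrm B_1)$ at $z_c$. ∎

Since $\chi(z_c)=\infty$, it follows that $\mu_\infty(z_c)=0$, and every memory is admissible at $z_c$.

## 5. Trees of fixed size

This section is devoted to the proof of Theorems 1 and 3. In Steps 1–3, statements involving $o(1)$ or $\sim$ hold in two regimes: as $\gamma\to0$, uniformly in the scale, and as the scale tends to infinity with $\lambda,\Lambda$ fixed.

*Step 1. Limits of the parameters.* There are constants $\mathsf a,\mathsf d,\mathsf v=1+O(\gamma^{1/70})$, independent of $z$, such that for admissible $s$,
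$$a_s\sim a(s):=\mathsf aA,\qquad D_s\sim D(s):=\mathsf dB,\qquad V_s\sim V(s):=\mathsf vA^{-3}.\tag{17}$$

The first regime was treated after (16). In the second, admissibility forces $z\to z_c$. Beyond a fixed memory $r$, the three quantities following (16) change by $O(u(r)^{1/70})$. At memory $r$, up to an error negligible at that scale, (5) and (10) express them through finite networks, whose weights are continuous on $(0,z_c]$. So these three quantities converge. The increments of $a_s^{9/2}$ then converge too, which proves (17).

We put $\alpha(s)=1/(a(s)^2V(s))$, which is of order $A$.

*Step 2. The decay rate near $z_c$.* For $z<z_c$, let $\mathfrak m=\mu_{\bar s}$. By (H1) and (H4),
$$Z_m^\infty\le3A(\bar s)e^{-\mathfrak mm},\qquad0\le\mathfrak m-\mu_r\le u(r)^{0.99}/r\quad(1\le r\le\bar s).$$
Moreover $r\le\bar s$ as soon as $\mathfrak mr\le u(r)^{1/50}$. At $z_c$, the second bound holds with $\mathfrak m=0$.

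Suppose $\mathfrak m\le\gamma^{1/1000}$, and take $s=1/\mathfrak m$. Recall that $\chi$ is a sum over lines, and $z\chi'$ a sum over forks with three lines. We claim that
$$\chi\sim a(s)/\mathfrak m,\qquad z\chi'\sim a(s)^3V(s)/\mathfrak m^3 .$$
Lines longer than $su^{-0.01}$ are negligible. If $s<\gamma^{-0.91}$, the claim follows from Lemma 8. Otherwise it follows from Lemma 11. Indeed, by cutting, the terms with a line shorter than $4Kr_1$ give a relative error $O^*(A^2u^{0.58})$.

If $\mathfrak m>\gamma^{1/1000}$, then $\chi\le C\gamma^{-1/1000}$. So the function $y(t)=\chi(z_ce^{-t})^{-2}$ satisfies $y'\sim2V(y^{-1/2})$ as long as $y\le\gamma^{1/250}$, and $y(0)=0$. As $V$ is slowly varying, $y\sim2tV(t^{-1/2})$. Therefore
$$\mathfrak m(z_ce^{-t})\sim\sqrt{2t/\alpha(t^{-1/2})}\qquad(t\le\gamma^{1/200}).\tag{18}$$

*Step 3. Smoothness of the size.* From now on $z=z_c$. Fix $y>0$, let $ru^{-0.04}\le b\le ru^{-0.95}$, and put $t=y\alpha/b^2$. Inserting $e^{-tS}$ changes $z_c$ into $z_ce^{-t}$, at which $r$ is admissible by (18). By (H1), (17) and (18),
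$$E_m^re^{-tS}\sim e^{-\sqrt{2y}\,m/b}\qquad(Kr\le m\le2b).$$
The case $m=2Kr$ and Lemma 4 show that the first and last $Kr$ sites of a line have size $o(1/t)$ in probability. Removing them gives
$$E^r_\infty e^{-tS_{[1,m]}}=e^{-\sqrt{2y}\,m/b}+o(1)\qquad(m\le b).\tag{19}$$

**Lemma 13.** *At every memory $r$, $S$ is smooth on $[ru^{-0.2},ru^{-0.95}]$.*

*Proof.* Suppose $ru^{-0.04}\le b(\theta)\le ru^{-0.95}$, and take $b=b(\theta)$. By (19), $\alpha S_{[1,b]}/b^2$ is close in law to a stable variable of index $1/2$, and $\theta S_{[1,Kr]}$ is small in probability. Lemma 7(1) gives $\rho^r(b,\theta)\le e^{-10}+o(1)$.

For $b(\theta)<ru^{-0.04}$ we use induction on $r$, and Lemma 7(2) with $b=ru^{-0.2}$.

- If $r\ge8$, take $s'=r/8$. The ratio of partition functions is $1-o(1)$, by (H1) and (H4).
- If $r<8$, take $s'=0$ and use Lemma 8. Here $|\theta|\ge u^{0.08}$. A bush has each of the sizes $1$ and $2$ with probability at least $c$, so $\rho^0(b/7,\theta)\le e^{-cb\theta^2}=o(1)$.

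It remains to bound $W_r^r[S=y]$. If $ru^{0.3}\ge1$, compare with that memory and use (8), which gives the bound $CA\phi(r)$. Otherwise the trivial bound $3A$ suffices. ∎

*Step 4. End of the proof of Theorems 1 and 3.* Fix $\lambda,\Lambda$ and let $n\to\infty$. Evaluate $a,D,\alpha$ at $\sqrt n$, and put
$$s_n=\sqrt{\alpha n},\qquad R_n=\sqrt{Ds_n}.$$
Fix $p\ge3$ and vectors $k_2,\dots,k_{p-1}$. Let $v_1$ be the root, let $v_2,\dots,v_p$ be independent uniform vertices, and set
$$\Psi=\exp\Big(i\sum_{j=2}^{p-1}k_j\cdot X_{v_j}/R_n\Big).$$
Note that $\Psi$ does not involve $v_p$. The skeleton decomposition reads
$$n^{p-1}c_n(z_c)\,Q_n[\Psi]=\sum_{\mathcal T}Z^\infty(\mathcal T)[\Psi;S=n].\tag{20}$$

Consider first the skeletons made of $p-2$ forks and $2p-3$ lines, with lengths $s_nx_e$ and $x_e\in[\varepsilon,1/\varepsilon]$. Let $x=\sum_ex_e$, and let $k_e$ be the sum of the $k_j$ such that $e$ separates $v_j$ from the root. We claim that, uniformly,
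$$Z^\infty(\mathcal T)[\Psi;S=n]=\frac{a\,\alpha^{2-p}}{n\sqrt{2\pi}}\Big(xe^{-x^2/2}\prod_ee^{-|k_e|^2x_e/2}+o(1)\Big).\tag{21}$$

We work at scale $s_n$, where $\Pi(\mathcal T)\sim a^{2p-3}V^{p-2}=a\alpha^{2-p}$, and begin with memory $r_1$. Apply Lemma 9 at $z_ce^{-y/n}$, together with (17) and (18). It shows that $S/n$ has limiting Laplace transform $e^{-x\sqrt{2y}}$, and that the rescaled displacements become independent Gaussian vectors, independent of $S/n$. The density of this stable law at $1$ is $xe^{-x^2/2}/\sqrt{2\pi}$.

Now apply (7) for $S$ to the middle third of the line ending at $v_p$, on which $\Psi$ does not depend. This justifies dominated convergence in the Fourier inversion of $\{S=n\}$, and proves (21) at memory $r_1$.

To pass to infinite memory, repeat the proofs of Lemmas 10 and 11 with the indicator of $\{S=n\}$ inserted. Since $p\ge3$, the path from $i$ to $j$ misses one of the terminal lines. Use the middle third of that line for the size constraint, as $J_1$ in (9). This is allowed at memories $r_1$ and $r_2$, by Lemma 13. Every bound gains a factor $C_\varepsilon/n$, and (21) follows.

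Next, for $p=3$, we bound the remaining skeletons. Let $m$ be the number of sites, so that there are $O(m^2)$ skeletons for each $m$. The main term in (20) has order $As_n$.

By (8) and Lemma 13, $Z_m^\infty[S=y]\le CA(m)^2m^{-2}$. Detaching the shortest line gives
$$Z^\infty(\mathcal T)[S=n]\le CA(m)^3m^{-2}.$$
Since $A^2\le u^{-4/9}$, the skeletons with $m\le us_n$ contribute $o(As_n)$. So do those with $m\le Ks_n$ that are not regular at scale $m$, since they form a fraction $O^*(u^{0.58})$ of the total.

For $m>Ks_n$, cut the remaining line in two as well. On one half use $1_{S\le n}\le e^{1-S/n}$ and Step 2. This gains a factor $CAe^{-cm/s_n}$, so these skeletons are negligible.

Finally, take a regular skeleton with $us_n\le m\le Ks_n$, at the memory $r_1$ of scale $m$. Apply (9) on one half of its longest line. On the other half, apply (19) and Lemma 4 to $\lfloor cm/s_n\rfloor$ separated blocks of length $s_n$. This gives
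$$Z^\infty(\mathcal T)[S=n]\le CAm^{-2}\big(e^{-cm/s_n}+\eta\big).$$
The skeletons not covered by (21) thus contribute at most $(C\varepsilon\log(1/\varepsilon)+o(1))As_n$.

The density $xe^{-x^2/2}$ has total mass one on shapes and edge lengths. Summing (21) with $p=3$ and $\Psi=1$, and letting $\varepsilon\to0$, we get
$$c_n(z_c)\sim\frac{a\sqrt\alpha}{\sqrt{2\pi}}\,n^{-3/2}.$$
By Stirling's formula and (17),
$$\mathcal Z_n\sim\mathsf a^{3/2}\mathsf v^{-1/2}\Big(\frac{9\gamma}4\log n\Big)^{1/3}(ez_c)^{-n}.$$
This is Theorem 1, with $\tau=1/(ez_c)$. We have $\tau<1$ because $\mathcal Z_n\le1$.

For general $p$, this equivalent and (21) show that the skeletons covered by (21) have $Q_n$-probability tending to one, as $n\to\infty$ and then $\varepsilon\to0$. Hence
$$\lim_{n\to\infty}Q_n[\Psi]=\sum_{\text{shapes}}\int_{\mathbb R_+^{2p-3}}xe^{-x^2/2}\prod_ee^{-|k_e|^2x_e/2}\,dx_e .$$
Every finite sample from the rescaled empirical measure therefore converges to a sample from ISE. This implies convergence in law of the random measures. Since
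$$R_n\sim\mathsf d^{1/2}(\mathsf a^2\mathsf v)^{-1/4}\,n^{1/4}\Big(\frac{9\gamma}4\log n\Big)^{1/9},$$
Theorem 3 follows on restoring the factor $R$. ∎

**Remark 2.** With the normalization (17), $a\sqrt\alpha=V^{-1/2}$. The exact amplitude in Theorem 1 is therefore $C_1=\mathsf v^{-1/2}(9\gamma/4)^{1/3}$. The factor $\mathsf a^{3/2}\mathsf v^{-1/2}$ displayed above is the same number when $\mathsf v$ is read there as the limit $\mathsf a^3\mathsf v$ of $a_s^3V_s$.

## References

[1] D. Aldous. Tree-based models for random distribution of mass. *J. Stat. Phys.* 73 (1993).

[2] R. Bauerschmidt, D. Brydges and G. Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. *Comm. Math. Phys.* 337 (2015).

[3] R. Bauerschmidt, G. Slade, A. Tomberg and B. Wallace. Finite-order correlation length for 4-dimensional weakly self-avoiding walk and $|\varphi|^4$ spins. *Ann. Henri Poincaré* 18 (2017).

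[4] E. Bolthausen. On the construction of the three dimensional polymer measure. *Probab. Theory Related Fields* 97 (1993).

[5] C. Borgs, J. Chayes, R. van der Hofstad and G. Slade. Mean-field lattice trees. *Ann. Comb.* 3 (1999).

[6] D. Brydges and J. Imbrie. Branched polymers and dimensional reduction. *Ann. of Math.* 158 (2003).

[7] F. Castell. Large deviations for intersection local times in critical dimension. *Ann. Probab.* 38 (2010).

[8] E. Derbez and G. Slade. The scaling limit of lattice trees in high dimensions. *Comm. Math. Phys.* 193 (1998).

[9] T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. *J. Stat. Phys.* 59 (1990).

[10] T. Hara and G. Slade. The number and size of branched polymers in high dimensions. *J. Stat. Phys.* 67 (1992).

[11] R. van der Hofstad and G. Slade. A generalised inductive approach to the lace expansion. *Probab. Theory Related Fields* 122 (2002).

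[12] H. Kesten. On the number of self-avoiding walks II. *J. Math. Phys.* 5 (1964).

[13] G. Lawler. *Intersections of Random Walks.* Birkhäuser (1991).

[14] T. Lubensky and J. Isaacson. Statistics of lattice animals and dilute branched polymers. *Phys. Rev. A* 20 (1979).

[15] G. Parisi and N. Sourlas. Critical behavior of branched polymers and the Lee–Yang edge singularity. *Phys. Rev. Lett.* 46 (1981).

[16] A. Tikhomirov. On the convergence rate in the central limit theorem for weakly dependent random variables. *Theory Probab. Appl.* 25 (1980).
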